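\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{property}[theorem]{Property}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\gog}{\mathfrak{g}}
\newcommand{\rmm}{\mathrm{m}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\bfone}{\mathbf{1}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}

\title[Multi-invariant measures without entropy]{Multi-invariant measures without entropy assumptions}
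\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a_1,a_2,\dots\geq2$ be pairwise coprime integers such that $\log a_j$ grows at most polynomially in $j$. We prove that the Lebesgue measure is the only non-atomic probability measure on $\bR/\bZ$ that is invariant under multiplication by every $a_j$. Nothing is assumed about entropy. The semigroups covered can have as few as $\exp((\log x)^\epsilon)$ elements below $x$, whereas the theorem of Einsiedler and Fish requires $x^\epsilon$ elements.

Corresponding results are obtained on tori and for dilations of nilmanifolds.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Main results}

Let $a_1,a_2,\dots$ be an infinite sequence of pairwise coprime integers, all at least $2$, and let $\Sigma\subset\bN$ be the multiplicative semigroup they generate, with $1$ included. It acts on $\bT=\bR/\bZ$ by multiplication. A Borel probability measure on $\bT$ is called {\bf invariant} if it is preserved by every map $x\mapsto a_jx$. Ergodicity always refers to the action of the whole of $\Sigma$. The uniform measure on a torus or nilmanifold $X$ is written $\rmm_X$.

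Furstenberg's conjecture predicts that two of the $a_j$ already force a non-atomic invariant measure to be $\rmm_\bT$. This is known for measures of positive entropy. Our main theorem dispenses with entropy, at the price of using infinitely many generators, which may however be extremely sparse.

\begin{theorem}\label{MainThm}
Suppose that for some $A\geq1$,
\begin{equation}\label{PolyEq}
\log a_j\leq Aj^A\quad\text{for all }j.
\end{equation}
Then $\rmm_\bT$ is the only non-atomic invariant measure. Every other ergodic invariant measure is supported on a finite set of rational points.
\end{theorem}

For instance, the $a_j$ can be any set of primes with at least $(\log x)^\epsilon$ members below $x$ for all large $x$, where $\epsilon>0$ is arbitrary. If $\log a_j$ is comparable to $j^A$, then
$$|\Sigma\cap[1,x]|\leq\exp\big((\log x)^{1/A+o(1)}\big).$$

The central step of the proof is valid for generators of doubly exponential size. It is a version of Rudolph's theorem in which any power growth of the information, however small the power, takes the place of positive entropy.

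\begin{theorem}\label{SlowThm}
Suppose that
\begin{equation}\label{WeakEq}
\log\log a_j=o(\sqrt j)\quad\text{as }j\to\infty.
\end{equation}
Let $\mu\neq\rmm_\bT$ be an ergodic invariant measure. Then for every $\epsilon>0$ and all sufficiently large $N$, some union of at most $\exp(N^\epsilon)$ intervals of length $e^{-N}$ has $\mu$-measure greater than $1-\epsilon$.
\end{theorem}

Zero entropy amounts to the same conclusion with $\exp(\epsilon N)$ intervals.

Theorem \ref{MainThm} determines the invariant measures on tori and the limits of finite orbits.

\begin{corollary}\label{TorusCor}
Assume \eqref{PolyEq}.
\begin{enumerate}
\item If $\mu$ is an ergodic invariant measure for the scalar action of $\Sigma$ on $\bT^d$, then $\mu$ is invariant under translations by a subtorus $T$, and its projection to $\bT^d/T$ is supported on finitely many rational points.
\item If $x_i\in\bQ/\bZ$ have denominators that tend to infinity and are coprime to all $a_j$, then the finite orbits $\Sigma x_i$ equidistribute in $\bT$.
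\end{enumerate}
\end{corollary}

It also gives a statement on nilmanifolds. Let $X=G/\Gamma$, where $\Gamma$ is a lattice in a simply connected nilpotent Lie group $G$. We call $X$ a {\bf Carnot nilmanifold} if the Lie algebra is a direct sum $\gog_1\oplus\dots\oplus\gog_s$ of rational subspaces with $[\gog_1,\gog_k]=\gog_{k+1}$ for all $k$, where $\gog_{s+1}=0$. The {\bf dilation} $\delta_a$ is the automorphism of $G$ that multiplies $\gog_k$ by $a^k$. The basic examples are the Heisenberg nilmanifolds, with $\delta_a(x,y,z)=(ax,ay,a^2z)$.

\begin{theorem}\label{NilThm}
Assume \eqref{PolyEq}. Let $X=G/\Gamma$ be a Carnot nilmanifold with $\delta_{a_j}\Gamma\subset\Gamma$ for all $j$, and let $\mu$ be an ergodic invariant probability measure for the action of $\Sigma$ by dilations. Then $\mu=\rmm_X$, unless some non-trivial character of the maximal torus factor $X_\ab=G/[G,G]\Gamma$ sends $\mu$ to a finitely supported measure.
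\end{theorem}

This has the shape of Wang's theorem \cite[Thm.~1.1]{W} on $\bZ^r$-actions by nilmanifold automorphisms. There, one of the obstructions to uniformity is an algebraic factor of zero entropy. For the actions considered here, that obstruction is reduced to a finite orbit.

We do not settle Furstenberg's conjecture itself. The proofs use in several places that the number of available generators grows with the scale, and they also use coprimality.

\subsection{Background}

Furstenberg \cite{F67} proved that an infinite closed subset of $\bT$ invariant under two multiplicatively independent integers is all of $\bT$. After work of Lyons \cite{L88}, the measure analogue was established under positive entropy by Rudolph \cite{R90} and Johnson \cite{J92}, and another proof was given by Host \cite{H95}. It was carried over to tori and solenoids by Katok--Spatzier \cite{KS96} and Einsiedler--Lindenstrauss \cite{EL03,EL22}, and to nilmanifolds by Wang \cite{W}. In each of these theorems, measures of zero entropy are left undetermined.

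Effective forms of the Rudolph--Johnson theorem are due to Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV}. Their estimate is informative when the entropy at scale $e^{-N}$ is at least of order $N/\log N$. Burton and Juschenko \cite{BJ1,BJ2} have recently studied such finite-scale bounds and the resulting decay rates of entropy. Hochman \cite{H26} has obtained results on dense orbits in zero entropy. Invariants that measure sublinear growth of information, of the kind appearing in Theorem \ref{SlowThm}, were studied by Katok and Thouvenot \cite{KT97}.

The closest predecessor of Theorem \ref{MainThm} is the following.

\begin{theorem}\label{EF}\cite{EF10}
If a multiplicative semigroup $\Sigma'\subset\bN$ satisfies $|\Sigma'\cap[1,x]|\geq x^\epsilon$ for some $\epsilon>0$ and all large $x$, then every ergodic $\Sigma'$-invariant probability measure on $\bT$ is either $\rmm_\bT$ or finitely supported.
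\end{theorem}

This needs no coprimality. On the other hand, by the Euler product, it can apply to $\Sigma$ only if $\sum_ja_j^{-t}=\infty$ for some $t>0$. Thus it requires polynomial growth of $a_j$ along a subsequence, where Theorem \ref{MainThm} requires polynomial growth of $\log a_j$. Einsiedler and Fish show that a non-atomic invariant measure has positive entropy and then appeal to Rudolph and Johnson. For the semigroups in Theorem \ref{MainThm}, their argument only produces information of order $N^\theta$ at scale $e^{-N}$, with $\theta>0$ small, and the positive entropy theory does not apply.

Rigidity is also known for certain thin semigroups whose generators have a special additive form, such as $p^j+l$; see Huang \cite{Hu17}. No additive structure is assumed here.

\subsection{Organization of paper}

Section \ref{SecPrelim} collects elementary lemmas. Section \ref{SecMain} introduces Property \ref{CubeProp}, which says that sets of nearly full measure contain approximate additive cubes of any dimension, and reduces the results on $\bT$ and $\bT^d$ to three propositions.

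Section \ref{SecLower} shows, following the idea of \cite{EF10}, that the information of a non-atomic invariant measure grows like a power.

Section \ref{SecProduct} contains the main new step, the passage from power growth to cubes. It can be regarded as a finite-scale, zero entropy substitute for the product structure of Einsiedler and Katok \cite{EK03}. The abundance of coprime multipliers prevents information from arriving in sudden jumps. A pigeonhole argument, similar to the correlation rounding of \cite{RT12}, then finds a scale at which the digits in several coprime bases are nearly independent.

Section \ref{SecFourier} shows that cubes force Fourier coefficients to vanish. Nilmanifolds are treated in Section \ref{SecNil}.

\section{Preliminaries}\label{SecPrelim}

Condition \eqref{WeakEq}, which follows from \eqref{PolyEq}, is assumed throughout. We use it in the form
\begin{equation}\label{SizeEq}
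\max\{\log a_j:\ j\leq2(\log\ell)^2\}=\ell^{o(1)}\quad\text{as }\ell\to\infty.
\end{equation}
Write $\|z\|$ for the distance from $z\in\bT$ to $0$, and set $e(z)=e^{2\pi iz}$ and $\hat\mu(h)=\int e(hz)\di\mu(z)$.

Atoms of an invariant measure are rational. Indeed, masses do not decrease along the $a_1$-orbit of an atom, so this orbit is finite. If the measure is ergodic and has an atom, then it is finitely supported, since the atoms of maximal mass form a finite set that $\Sigma$ maps into itself.

\subsection{Coprime multipliers}

For $\tau>0$, let $a_j(\tau)$ be the largest power of $a_j$ not exceeding $e^\tau$. Thus
$$e^\tau/a_j<a_j(\tau)\leq e^\tau.$$

\begin{lemma}\label{TwoMult}
Let $b,b'\in\bN$ be coprime and $(b+b')\delta<1$. If $\|bz\|\leq\delta$ and $\|b'z\|\leq\delta$, then $\|z\|\leq\delta/b$.
\end{lemma}
\begin{proof}
Lift $z$ to $\bR$ and write $z=(k+t)/b=(k'+t')/b'$ with $k,k'\in\bZ$ and $|t|,|t'|\leq\delta$. The integer $b'k-bk'=bt'-b't$ has absolute value less than $1$, so it vanishes. Hence $b$ divides $k$.
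\end{proof}

Let $\ell$ be large, $1\leq n\leq(\log\ell)^2$, and $b_j=a_j(\ell/2)$. By \eqref{SizeEq}, $b_j\geq e^{\ell/4}$ for $j\leq n$. So by Lemma \ref{TwoMult}, every $z\in\bT$ satisfies
\begin{equation}\label{SieveEq}
\frac1n\sum_{j=1}^n\bfone\big\{\|b_jz\|\leq e^{-\ell}\big\}\leq\frac1n+\bfone\big\{\|z\|\leq e^{-5\ell/4}\big\}.
\end{equation}

\begin{lemma}\label{NonConc}
For every $\epsilon>0$ there is $\eta>0$ such that every invariant measure $\nu$ satisfies $\nu\{z:0<\|z\|\leq\eta\}\leq\epsilon$.
\end{lemma}
\begin{proof}
Integrate \eqref{SieveEq} against $\nu$ with $n=\lfloor(\log\ell)^2\rfloor$, and sum over $\ell=(5/4)^i\ell_1$, $i\geq0$. This gives $\nu\{\|z\|\leq e^{-\ell_1}\}\leq\nu\{0\}+O(1/\log\ell_1)$.
\end{proof}

\subsection{Averages along the semigroup}

For large $L$, define a random element of $\Sigma$ by
$$\sigma_L=\prod_{j\leq(\log L)^2}a_j^{k_j},$$
where the $k_j$ are independent and $k_j$ is uniformly distributed on the integers in $[0,L/(2j^2\log a_j)]$. Note that $\sigma_L\leq e^L$. If $j\leq(\log L)^2$ and $b$ is a power of $a_j$, then for all $F\subset\bN$,
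\begin{equation}\label{FolnerEq}
\big|\bP(b\sigma_L\in F)-\bP(\sigma_L\in F)\big|\leq\frac{2j^2\log b}{L}.
\end{equation}
Set $S_L(x)=\bE\,e(\sigma_Lx)$.

\begin{lemma}\label{MeanErg}
If $\mu$ is invariant and ergodic, then $S_L\to\hat\mu(1)$ in $L^2(\mu)$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Each $a_j$ acts isometrically on $L^2(\mu)$. A function orthogonal to all the coboundaries $f(a_jx)-f(x)$ is therefore invariant, and hence constant. By \eqref{FolnerEq}, the averages of a coboundary along $\sigma_L$ tend to $0$ in $L^2(\mu)$. As the averaging operators are contractions, they converge strongly to the projection onto the constants.
\end{proof}

\subsection{Information functions}

For a measurable function $\xi$ on $(\bT,\mu)$ with finitely many values, put
$$I(\xi)(x)=-\log\mu\{x':\xi(x')=\xi(x)\}.$$
We write $I(\xi,\zeta)$ for the information of the pair, and $I(\xi|\zeta)=I(\xi,\zeta)-I(\zeta)$. The usual entropy inequalities hold pointwise, outside small sets.

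\begin{lemma}\label{InfoIneq}
Let $\lambda>0$. Each of the following holds outside a set of measure at most $e^{-\lambda}$:
\begin{enumerate}
\item $I(\xi)\leq I(\xi,\zeta)\leq I(\zeta)+\log K+\lambda$, provided that $\xi$ takes at most $K$ values on each level set of $\zeta$;
\item $I(\xi,\xi',\zeta)+I(\zeta)\leq I(\xi,\zeta)+I(\xi',\zeta)+\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Summing over the values of the variables gives
$$\int e^{I(\xi,\zeta)-I(\zeta)}\di\mu\leq K,\qquad
\int e^{I(\xi,\xi',\zeta)+I(\zeta)-I(\xi,\zeta)-I(\xi',\zeta)}\di\mu\leq1.$$
Apply Markov's inequality.
\end{proof}

For real $W\geq0$, let $\cP_W$ be the partition of $\bT=[0,1)$ into $\lceil e^W\rceil$ equal intervals, and let $I_W(x)=-\log\mu(\cP_W(x))$. The atoms have length between $e^{-W}/2$ and $e^{-W}$, and $\int I_W\di\mu\leq W+1$.

\begin{definition}\label{PosExp}
The measure $\mu$ has {\bf positive exponent} if for some $\epsilon\in(0,1)$ there are arbitrarily large $N$ with $\mu\{I_N>N^\epsilon\}\geq\epsilon$.
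\end{definition}

\subsection{Boxes}

The next lemma is a weighted form of a theorem of Erd\H os \cite{E64}.

\begin{lemma}\label{Box}
Let $\nu_1,\dots,\nu_m$ be probability measures on finite sets, and let $\cA$ be a subset of the product of these sets. Suppose that $\nu_i(t_i)\leq\rho$ for all $t\in\cA$ and all $i$, and that
$$(\nu_1\times\dots\times\nu_m)(\cA)^{2^m}>m\rho.$$
Then $\cA$ contains a product of $m$ two-element sets.
\end{lemma}
\begin{proof}
Choose $t_i^0,t_i^1$ with law $\nu_i$, all independently. By $m$ applications of the Cauchy--Schwarz inequality, one for each coordinate, the probability that $\prod_i\{t_i^0,t_i^1\}\subset\cA$ is at least $(\nu_1\times\dots\times\nu_m)(\cA)^{2^m}$. The probability that $t^0\in\cA$ and $t_i^1=t_i^0$ for some $i$ is at most $m\rho$.
\end{proof}

\section{The main argument}\label{SecMain}

\subsection{Statement of the cube property}

\begin{definition}
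A point $w\in\bQ/\bZ$ is an {\bf $(R,L)$-edge} if $w\neq0$ and its denominator is at most $e^{L/R}$ and coprime to $a_j$ for all $j\leq(\log L)^2$.

An {\bf $(m,R,L)$-cube} is a family of points $y_\omega\in\bT$, $\omega\in\{0,1\}^m$, for which there are $y\in\bT$ and $(R,L)$-edges $w_1,\dots,w_m$ with
$$\Big\|y_\omega-y-\sum_{i=1}^m\omega_iw_i\Big\|\leq e^{-2L}\quad\text{for all }\omega.$$
\end{definition}

We are interested in the following property of a measure $\mu$.

\begin{property}\label{CubeProp}{\rm(Cubes)}
For all $m,R\in\bN$ there are $p_0>0$ and arbitrarily large $L$ such that every Borel set $Y$ with $\mu(Y)>1-p_0$ contains an $(m,R,L)$-cube.
\end{property}

It is essential that $p_0$ does not depend on $L$, because Lemma \ref{MeanErg} comes with no rate. The following three propositions are proved in Sections \ref{SecLower}, \ref{SecProduct} and \ref{SecFourier} respectively.

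\begin{proposition}\label{LowerProp}
Under \eqref{PolyEq}, every non-atomic invariant measure has positive exponent.
\end{proposition}

\begin{proposition}\label{ProductProp}
An invariant measure with positive exponent has Property \ref{CubeProp}.
\end{proposition}

\begin{proposition}\label{FourierProp}
An ergodic invariant measure $\mu$ with Property \ref{CubeProp} satisfies $\hat\mu(1)=0$.
\end{proposition}

\subsection{The proof}

For $h\in\bN$, let $h_*\mu$ be the image of $\mu$ under $x\mapsto hx$. It inherits invariance, ergodicity and absence of atoms from $\mu$.

\begin{proof}[Proof of Theorem \ref{MainThm}]
Let $\mu$ be ergodic and non-atomic. The three propositions, applied to $h_*\mu$, show that $\hat\mu(h)=0$ for every $h\in\bN$. So $\mu=\rmm_\bT$.

An ergodic measure with an atom is supported on finitely many rational points. A general non-atomic invariant measure gives mass $0$ to $\bQ/\bZ$, so almost all of its ergodic components are non-atomic, and hence equal to $\rmm_\bT$.
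\end{proof}

\begin{proof}[Proof of Theorem \ref{SlowThm}]
We may assume $\epsilon<1$. Choose $h\in\bN$ with $\hat\mu(h)\neq0$. By Propositions \ref{ProductProp} and \ref{FourierProp}, $h_*\mu$ does not have positive exponent. So for large $N$, the atoms of $\cP_N$ with $h_*\mu$-measure at least $\exp(-N^{\epsilon/2})$ have total measure greater than $1-\epsilon$. Their preimages under $x\mapsto hx$ are covered by at most $h\exp(N^{\epsilon/2})$ intervals of length $e^{-N}$.
\end{proof}

\subsection{Tori and finite orbits}

\begin{proof}[Proof of Corollary \ref{TorusCor}]
(1) The characters $\chi$ of $\bT^d$ for which $\chi_*\mu$ is finitely supported form a subgroup of $\bZ^d$ with torsion-free quotient. Its annihilator is a subtorus $T$, and the projection of $\mu$ to $\bT^d/T$ is supported on finitely many rational points. For every other character, $\chi_*\mu=\rmm_\bT$ by Theorem \ref{MainThm}, so the Fourier coefficient of $\mu$ at $\chi$ vanishes. Hence $\mu$ is $T$-invariant.

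(2) The uniform measure $\mu_i$ on $\Sigma x_i$ is invariant. Let $\mu$ be a weak$^*$ limit point and $h\in\bN$. For large $i$ we have $h_*\mu_i\{0\}=0$. So, with $\epsilon$ and $\eta$ as in Lemma \ref{NonConc}, $h_*\mu\{\|z\|<\eta\}\leq\epsilon$. Thus $h_*\mu\{0\}=0$ for all $h$, which means that $\mu$ has no rational atoms. Being invariant, it has no atoms at all, and $\mu=\rmm_\bT$.
\end{proof}

\section{Growth of information}\label{SecLower}

In this section we prove Proposition \ref{LowerProp}. Assume \eqref{PolyEq}, set $\theta=1/(A+2)$, and let $\mu$ be invariant and non-atomic. Denote by $E(Q,\ell)$ the set of points within distance $e^{-\ell}$ of a rational number with denominator at most $Q$.

\begin{lemma}\label{Dioph}
$\mu\big(E(e^{N/10},N)\big)\to0$ as $N\to\infty$.
\end{lemma}
\begin{proof}
Let $\ell$ be large and $1\leq Q\leq e^{\ell/5}$. Put $n=\lfloor\ell^\theta\rfloor$, $k=\lceil\sqrt n\rceil$ and $b_j=a_j(\ell/2)$. By \eqref{PolyEq}, $b_j\geq e^{\ell/4}$ for $j\leq n$.

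Suppose that $b_jz\in E(Q,\ell)$ for $k$ different indices $j\leq n$. For each of them, $z$ is within $e^{-\ell}/b_j$ of a rational $\rho_j$ such that $b_j\rho_j$ has denominator at most $Q$. If $\rho_i\neq\rho_j$, then
$$\frac1{b_ib_jQ^2}\leq\|\rho_i-\rho_j\|\leq\frac{(b_i+b_j)e^{-\ell}}{b_ib_j}\leq\frac{2e^{-\ell/2}}{b_ib_j},$$
which is false for large $\ell$. So all the $\rho_j$ coincide. Let $q$ be their denominator. The $k$ numbers $\gcd(q,b_j)$ are pairwise coprime divisors of $q$, so one of them is at most $q^{1/k}$. Since $q/\gcd(q,b_j)\leq Q$, we get $q\leq Q^{k/(k-1)}$, and hence $z\in E(Q^{k/(k-1)},5\ell/4)$.

Averaging over $j\leq n$ and using invariance, we obtain
\begin{equation}\label{DiophEq}
\mu\big(E(Q,\ell)\big)\leq\frac kn+\mu\big(E(Q^{k/(k-1)},5\ell/4)\big).
\end{equation}
Iterate \eqref{DiophEq} along $\ell_i=(5/4)^iN$, starting from $Q=e^{N/10}$. For large $N$ the product of all the exponents $k/(k-1)$ is at most $2$, so $Q$ never exceeds $e^{N/5}$. The terms $k/n$ add up to $O(N^{-\theta/2})$. Finally, the sets $E(e^{N/5},\ell_i)$ decrease to a finite set as $i\to\infty$, and this set has measure $0$.
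\end{proof}

\begin{proof}[Proof of Proposition \ref{LowerProp}]
Let $s=\lfloor N^\theta\rfloor$, and let $F\subset\Sigma$ consist of the $2^s$ products of subsets of $\{a_1,\dots,a_s\}$. For large $N$, these are at most $\exp(As^{A+1})\leq e^{N/10}$. If $x\notin E(e^{N/10},N)$, then $\|(\sigma-\sigma')x\|>e^{-N}$ for distinct $\sigma,\sigma'\in F$. So the points $\sigma x$, $\sigma\in F$, lie in distinct atoms of $\cP_N$.

The set $Y=\{I_N\leq\frac s2\log2\}$ is a union of at most $2^{s/2}$ atoms. Therefore
$$\mu(Y)=\int2^{-s}\sum_{\sigma\in F}\bfone_Y(\sigma x)\di\mu(x)\leq2^{-s/2}+\mu\big(E(e^{N/10},N)\big),$$
which tends to $0$. Thus Definition \ref{PosExp} is satisfied with $\epsilon=\theta/2$.
\end{proof}

\section{Product structure at a finite scale}\label{SecProduct}

This section establishes Proposition \ref{ProductProp}. Let $\mu$ be invariant with positive exponent, let $\epsilon$ be as in Definition \ref{PosExp}, and let $m,R\in\bN$ be given. Set
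$$\kappa=\frac{\epsilon^2}{200},\qquad p=\Big(\frac\kappa6\Big)^m,\qquad\gamma=\frac{2^{-m-1}\kappa}{12},$$
and fix a multiple $r$ of $m$ with
\begin{equation}\label{rEq}
r\geq\max\Big(4,\ R,\ \frac{12m^2}{p\gamma}\Big).
\end{equation}
We will verify Property \ref{CubeProp} with $p_0=p/8$.

Below, $N$ tends to infinity through the values given by Definition \ref{PosExp}. The symbols $O(\cdot)$ and $o(\cdot)$ refer to this limit. They may depend on the constants just fixed, but are uniform in points and indices.

\subsection{Choice of scale}

Put $B=N^{\epsilon/2}$ and
$$g(W)=\int\log(B+I_W)\di\mu.$$
We average the logarithm of the information, because the average of the information itself may be dominated by a set of very small measure.

By the choice of $N$, $g(N)\geq\log B+\frac{\epsilon^2}2\log N$. By Jensen's inequality, $g(W)\leq\log(3B)$ when $W\leq B$. The sequence $(3/4)^iN$ falls below $B$ within $4\log N$ steps. Hence for large $N$ there is $W\in[B,N]$ with
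\begin{equation}\label{GrowthEq}
g(W)-g(3W/4)\geq\frac{\epsilon^2}{10}=20\kappa.
\end{equation}
Fix this $W$, and set
$$\tau=\frac W{4r},\qquad n=\lfloor(\log N)^2\rfloor,\qquad\Delta=\log N+\max_{j\leq2n}\log a_j.$$
By \eqref{SizeEq}, $\Delta=o(B)$.

In the rest of this section, indices $i,j$ range over $\{n+1,\dots,2n\}$. Let $b_j=a_j(\tau)$. For a set $J$ of at most $3r$ indices, define
$$b_J=\prod_{j\in J}b_j,\qquad W_J=W-|J|\tau,\qquad\xi_J(x)=\cP_{W_J}(b_Jx).$$
Let $\phi(J)=I(\xi_J)$, a function of $x$. By invariance, $\phi(J)(x)=I_{W_J}(b_Jx)$. For $j\notin J$, the information lost on multiplying by $b_j$ is
$$D(j|J)=\phi(J)-\phi(J\cup\{j\}).$$

\subsection{Absence of jumps}

\begin{lemma}\label{Supermod}
There is a set $X_0\subset\bT$ of measure $1-O(1/N)$ on which
\begin{equation}\label{SupermodEq}
D(j|J)\geq-O(\Delta),\qquad D(j|J\cup\{i\})\geq D(j|J)-O(\Delta),
\end{equation}
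for all $J$ and all distinct $i,j\notin J$ for which the terms are defined.
\end{lemma}
\begin{proof}
We apply Lemma \ref{InfoIneq} with $\lambda=2\log N$. This is done $O(n^{3r})$ times, so the exceptional sets have total measure $O(1/N)$.

As $b_j\leq e^\tau$, the variable $\xi_{J\cup\{j\}}$ takes $O(1)$ values on each level set of $\xi_J$. This gives the first inequality.

For the second, write $\xi=\xi_{J\cup\{i\}}$, $\xi'=\xi_{J\cup\{j\}}$ and $\zeta=\xi_{J\cup\{i,j\}}$, where $|J|\leq3r-2$. If $x$ and $x'$ give the same value to both $\xi$ and $\xi'$, then $z=b_J(x-x')$ satisfies $\|b_iz\|,\|b_jz\|\leq e^{\tau-W_J}$. Since $W_J\geq W/4+2\tau$, Lemma \ref{TwoMult} applies, and $\|z\|\leq a_ie^{-W_J}$. So $\xi_J$ takes $O(a_i)$ values on each level set of $(\xi,\xi')$. Therefore
\begin{align*}
\phi(J)&\leq I(\xi,\xi',\zeta)+O(\Delta)\\
&\leq I(\xi,\zeta)+I(\xi',\zeta)-I(\zeta)+O(\Delta)\\
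&\leq I(\xi)+I(\xi')-I(\zeta)+O(\Delta),
\end{align*}
which is the second inequality.
\end{proof}

Given $x$ and $J$ with $|J|\leq2r$, call $j\notin J$ a {\bf jump} for $J$ if
$$D(j|J)>\frac2r\big(B+\phi(J)\big).$$

\begin{lemma}\label{FewJumps}
For large $N$, at every $x\in X_0$ each such $J$ has fewer than $r$ jumps.
\end{lemma}
\begin{proof}
Suppose $J'$ is a set of $r$ jumps. Adding its elements to $J$ one at a time and using \eqref{SupermodEq}, we get
\begin{align*}
\phi(J)\geq\phi(J)-\phi(J\cup J')&\geq\sum_{j\in J'}D(j|J)-O(\Delta)\\
&>2\big(B+\phi(J)\big)-O(\Delta).
\end{align*}
This is impossible, since $\phi(J)\geq0$ and $\Delta=o(B)$.
\end{proof}

The point is that $r$ is fixed, while there are $n$ indices to choose from. A random index is a jump with probability only $O(1/n)$.

\subsection{Getting additivity}

Let $H=B+I_W=B+\phi(\emptyset)$. Normalize the losses by
$$d(j|J)=\frac{rD(j|J)}H,\qquad\bar d(j|J)=\min\big(3,\max(0,d(j|J))\big).$$
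On $X_0$, the inequalities \eqref{SupermodEq} hold for $d$ and for $\bar d$ with errors $o(1)$. Moreover, $d(j|J)\leq2+o(1)$ on $X_0$ unless $j$ is a jump for $J$.

Choose $x$ with law $\mu$ and, independently, a uniformly random sequence $j_1,\dots,j_{2r+1}$ of distinct indices. Put $J_k=\{j_1,\dots,j_k\}$ and
$$u_k=\bE\,\bar d(j_{k+1}|J_k),\qquad0\leq k\leq2r.$$
By exchangeability of the indices and \eqref{SupermodEq}, for $k<2r$ we have
\begin{equation}\label{MonoEq}
u_k=\bE\,\bar d(j_{k+2}|J_k)\leq u_{k+1}+o(1).
\end{equation}

\begin{lemma}\label{PosLoss}
For large $N$, $u_k\geq\kappa$ whenever $r\leq k\leq2r$.
\end{lemma}
\begin{proof}
Since $b_{J_r}x$ has law $\mu$ and $W_{J_r}=3W/4$, inequality \eqref{GrowthEq} reads
\begin{equation}\label{LogEq}
20\kappa\leq\bE\log\frac H{B+\phi(J_r)}.
\end{equation}
Let $\cG$ be the event that $x\in X_0$ and that $j_{k+1}$ is not a jump for $J_k$ for any $k<r$. By Lemma \ref{FewJumps}, its complement has probability $q=O(1/n)$. As $\bE H\leq3N$, Jensen's inequality bounds the contribution of the complement to \eqref{LogEq} by
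$$\bE(\bfone_{\cG^c}\log H)\leq q\log\frac{3N}q=O\Big(\frac{\log N}n\Big)=o(1).$$

On $\cG$ we have $B+\phi(J_r)\geq(1-2/r)^rH\geq H/16$. Using $\log t\leq t-1$, we find that on $\cG$,
$$\log\frac H{B+\phi(J_r)}\leq\frac{\sum_{k<r}D(j_{k+1}|J_k)}{B+\phi(J_r)}\leq\frac{16}r\sum_{k<r}\bar d(j_{k+1}|J_k).$$
Hence $\frac1r\sum_{k<r}u_k\geq\frac54\kappa-o(1)$, and the lemma follows from \eqref{MonoEq}.
\end{proof}

For disjoint sets $J,J'$ of indices and $j\in J'$, write
$$d_j^-=d(j|J),\qquad d_j^+=d\big(j\,|\,(J\cup J')\setminus\{j\}\big).$$
These are the normalized losses at $j$ when it is the first, respectively the last, element of $J'$ to be added to $J$.

\begin{lemma}\label{Additive}
For large $N$ there are disjoint sets $J,J'$ with $|J'|=m$ and $|J\cup J'|\leq2r$, and a set $X_1\subset X_0$ with $\mu(X_1)\geq p/2$, such that on $X_1$,
\begin{equation}\label{AddEq}
d_j^-\geq\frac\kappa2\ \text{ for all }j\in J',\qquad\sum_{j\in J'}(d_j^+-d_j^-)\leq\gamma.
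\end{equation}
\end{lemma}
\begin{proof}
As $0\leq u_k\leq3$, there is $k\in\{r,r+m,\dots,2r-m\}$ with $u_{k+m}-u_k\leq3m/r$. Take the random sets $J=J_k$ and $J'=J_{k+m}\setminus J_k$.

Let $\rho(x,J)$ be the proportion of indices $j\notin J$ with $d(j|J)\geq\kappa/2$. By Lemma \ref{PosLoss}, $\kappa\leq u_k\leq\kappa/2+3\bE\rho$, so $\bE\rho\geq\kappa/6$. Given $x$ and $J$, the set $J'$ is uniformly distributed among the $m$-element sets disjoint from $J$. Hence the first condition in \eqref{AddEq} holds with probability
$$\bE\rho^m-O(1/n)\geq p-o(1).$$

Next, let $Z=\sum_{j\in J'}(\bar d_j^+-\bar d_j^-)$, where bars denote truncation to $[0,3]$ as before. This variable is bounded, and $Z\geq-o(1)$ when $x\in X_0$. By exchangeability and \eqref{MonoEq},
$$\bE Z=m(u_{k+m-1}-u_k)\leq\frac{3m^2}r+o(1).$$
By Markov's inequality and \eqref{rEq}, $\bP(Z>\gamma)\leq p/4+o(1)$.

Finally, by Lemma \ref{FewJumps} and exchangeability, with probability $1-o(1)$ we have $x\in X_0$ and no $j\in J'$ is a jump for $(J\cup J')\setminus\{j\}$. In this case $d_j^-\leq d_j^++o(1)\leq2+o(1)$. If also $d_j^-\geq\kappa/2$, then truncation changes neither $d_j^-$ nor $d_j^+$.

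Altogether, the probability that $x\in X_0$ and \eqref{AddEq} holds is at least $3p/4-o(1)$. It remains to fix $J$ and $J'$ by Fubini's theorem.
\end{proof}

\subsection{Getting cubes}

\begin{proof}[Proof of Proposition \ref{ProductProp}]
Let $L=W/4$, which tends to infinity with $N$, and let $Y$ be a Borel set with $\mu(Y)>1-p/8$. Take $J,J',X_1$ from Lemma \ref{Additive}.

Write $b=b_{J'}$ and $V=W_{J\cup J'}\geq2L$. Let $y=y(x)\in[0,1)$ represent $b_Jx$; its law is $\mu$. With braces denoting the fractional part, define
$$\zeta=\xi_{J\cup J'}=\cP_V(\{by\}),\qquad t_j=\lfloor by\rfloor\bmod b_j,\qquad t=(t_j)_{j\in J'}.$$
By the Chinese remainder theorem, $t$ determines $\lfloor by\rfloor$. Moreover,
\begin{equation}\label{DigitEq}
y=\frac{\lfloor by\rfloor+\{by\}}b,\qquad\Big\{\frac b{b_j}y\Big\}=\frac{t_j+\{by\}}{b_j}.
\end{equation}
By the second identity, each of the two variables $(t_j,\zeta)$ and $\xi_{(J\cup J')\setminus\{j\}}$ takes $O(a_j)$ values on the level sets of the other. By the first, $\xi_J$ takes $O(\prod_{j\in J'}a_j)$ values on the level sets of $(t,\zeta)$. Apply Lemma \ref{InfoIneq}(1) with $\lambda=2\log N$, and then \eqref{SupermodEq}. On $X_0$, outside a set of measure $o(1)$, we get
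\begin{equation}\label{CondEq}
\begin{split}
I(t_j|\zeta)&=\frac Hrd_j^++O(\Delta),\\
I(t|\zeta)&\geq\phi(J)-\phi(J\cup J')-O(\Delta)\geq\frac Hr\sum_{j\in J'}d_j^--O(\Delta).
\end{split}
\end{equation}

For large $N$, the set of $x\in X_1$ for which \eqref{CondEq} holds, $y(x)\in Y$ and $H(x)\leq N^2$ has measure at least $p/4$. It therefore has a subset $X_2$ of measure at least $p/(16\log N)$ on which $H_0\leq H<2H_0$, for some constant $H_0\geq B$. Put $h=\kappa H_0/(4r)$. Since $\Delta=o(H_0)$ and $d_j^+\geq d_j^--o(1)$, it follows from \eqref{AddEq} and \eqref{CondEq} that on $X_2$,
\begin{equation}\label{IndepEq}
I(t_j|\zeta)\geq h,\qquad\sum_{j\in J'}I(t_j|\zeta)-I(t|\zeta)\leq\frac{3\gamma H_0}r=2^{-m-1}h.
\end{equation}

Fix a level set $C$ of $\zeta$ in which $X_2$ has conditional measure at least $p/(16\log N)$. Let $\nu$ and $\nu_j$ be the conditional laws of $t$ and $t_j$ on $C$, and let $\cA=t(X_2\cap C)$. By \eqref{IndepEq}, every $v\in\cA$ satisfies
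$$\nu_j(v_j)\leq e^{-h},\qquad\prod_{j\in J'}\nu_j(v_j)\geq\exp(-2^{-m-1}h)\,\nu(v).$$
As $h\geq\kappa N^{\epsilon/2}/(4r)$, for large $N$ we obtain
$$\Big(\prod_{j\in J'}\nu_j\Big)(\cA)^{2^m}\geq\Big(\frac p{16\log N}\Big)^{2^m}e^{-h/2}>me^{-h}.$$
By Lemma \ref{Box}, $\cA$ contains a product $\prod_{j\in J'}\{t_j^0,t_j^1\}$ with $t_j^0\neq t_j^1$.

For $\omega\in\{0,1\}^{J'}$, choose $x_\omega\in X_2\cap C$ with $t_j(x_\omega)=t_j^{\omega_j}$ for all $j$, and let $y_\omega=y(x_\omega)\in Y$. Let $c_j\in\bZ/b\bZ$ be congruent to $t_j^1-t_j^0$ modulo $b_j$ and to $0$ modulo $b/b_j$. Then $w_j=c_j/b\in\bT$ is non-zero, and its denominator divides $b_j$. Since $b_j\leq e^\tau=e^{L/r}\leq e^{L/R}$ and $j\geq n+1>(\log L)^2$, it is an $(R,L)$-edge.

By construction,
$$\lfloor by_\omega\rfloor\equiv\lfloor by_0\rfloor+\sum_{j\in J'}\omega_jc_j\pmod b,$$
and all the $\{by_\omega\}$ lie in one atom of $\cP_V$. So \eqref{DigitEq} gives
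$$\Big\|y_\omega-y_0-\sum_{j\in J'}\omega_jw_j\Big\|\leq e^{-V}\leq e^{-2L}.$$
Thus the $y_\omega$ form an $(m,R,L)$-cube in $Y$. How large $N$ had to be did not depend on $Y$, so Property \ref{CubeProp} holds.
\end{proof}

\section{Consequence of the cube property}\label{SecFourier}

To prove Proposition \ref{FourierProp}, we first show that multiplication by $\sigma_L$ usually keeps an edge at a definite distance from $0$.

\begin{lemma}\label{Edge}
For every $\epsilon>0$ there are $\eta\in(0,\frac12)$ and $R\in\bN$ such that, for all large $L$ and all $(R,L)$-edges $w$,
$$\bP(\|\sigma_Lw\|\leq\eta)\leq\epsilon.$$
\end{lemma}
\begin{proof}
Let $f(\ell)=\bP(\|\sigma_Lw\|\leq e^{-\ell})$. Since $\sigma_L$ is coprime to the denominator of $w$, the point $\sigma_Lw$ is non-zero. So $f(\ell)=0$ for $\ell>L/R$.

Let $\ell_1$ be a large constant. For $\ell_1\leq\ell\leq L/R$, apply \eqref{SieveEq} to $z=\sigma_Lw$ with
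$$n=\big\lfloor\min\big((\log\ell)^2,(L/\ell)^{1/3}\big)\big\rfloor.$$
Taking expectations and using \eqref{FolnerEq},
$$f(\ell)-f(5\ell/4)\leq\frac1n+\frac{n^2\ell}L\leq\frac2{(\log\ell)^2}+3\Big(\frac\ell L\Big)^{1/3}.$$
Summing over the values $\ell=(5/4)^i\ell_1\leq L/R$ gives
$$f(\ell_1)=O\big(1/\log\ell_1+R^{-1/3}\big)$$
with an absolute constant. Choose $\ell_1$ and $R$ large, and let $\eta=e^{-\ell_1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{FourierProp}]
Suppose $c=\hat\mu(1)\neq0$. Take $\eta$ and $R$ from Lemma \ref{Edge} with $\epsilon=|c|/10$, and choose $m$ so that $(\cos\pi\eta)^{m/2}\leq\epsilon$. By Lemma \ref{MeanErg}, the measure of
$$Y_L=\{y:|S_L(y)-c|\leq|c|/2\}$$
tends to $1$. So by Property \ref{CubeProp}, for arbitrarily large $L$ the set $Y_L$ contains an $(m,R,L)$-cube $(y_\omega)$, with edges $w_1,\dots,w_m$. As $\sigma_L\leq e^L$,
$$\frac{|c|}2\leq\Big|2^{-m}\sum_\omega S_L(y_\omega)\Big|\leq\bE\prod_{i=1}^m|\cos(\pi\sigma_Lw_i)|+2\pi e^{-L}.$$
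By Lemma \ref{Edge} and Markov's inequality, with probability at least $1-2\epsilon$ we have $\|\sigma_Lw_i\|>\eta$ for at least half of the $i$. The product is then at most $\epsilon$. Hence $|c|/2\leq3|c|/10+2\pi e^{-L}$, which is false for large $L$.
\end{proof}

This completes the proofs of Theorems \ref{MainThm} and \ref{SlowThm} and of Corollary \ref{TorusCor}.

\section{Case of nilmanifolds}\label{SecNil}

We prove Theorem \ref{NilThm} by induction along central extensions, as in \cite{W}. Theorem \ref{MainThm} will show that the conditional measures on the fibers are uniform or essentially atomic. The second possibility is ruled out by differencing along a $p$-adic subgroup, in the spirit of Bhattacharya's proof of isomorphism rigidity \cite{B08}.

Note that \eqref{PolyEq} survives, with a larger $A$, if we raise all $a_j$ to a fixed power or delete $a_1$.

\subsection{The adelic cover}

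Regard $G$ as a unipotent group over $\bQ$. Let $\Omega=G(\bA)/G(\bQ)$, a compact space with uniform measure $\rmm_\Omega$. Every $\delta_a$, $a\in\bQ^\times$, acts on $\Omega$ by a homeomorphism preserving $\rmm_\Omega$.

The closure $K$ of $\Gamma$ in the group of finite adelic points is compact and open. By strong approximation and the congruence subgroup property for unipotent groups (see \cite{PR94}),
$$G(\bA)=(G(\bR)\times K)\,G(\bQ),\qquad K\cap G(\bQ)=\Gamma.$$
So $X=K\backslash\Omega$. Since $\delta_{a_j}K\subset K$, the projection $\Omega\to X$ is $\Sigma$-equivariant.

Each $\delta_{a_j}$ is mixing on $(\Omega,\rmm_\Omega)$. Indeed, the groups $\delta_{n!}K$ shrink to the identity, so the functions on the factors $\delta_{n!}K\backslash\Omega$ are dense in $L^2(\rmm_\Omega)$. On each of these factors, $\delta_{a_j}$ acts as an expanding nilmanifold endomorphism, which is mixing.

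Suppose $G$ is not abelian, so that the last non-zero layer $\gog_s$ has $s\geq2$. Let $Z$ be the subgroup corresponding to a rational line in $\gog_s$. It is central and lies in $[G,G]$, and $G/Z$ is again of Carnot type. Then $\Omega$ is a principal bundle over the corresponding space $\dot\Omega$ for $G/Z$. Its structure group is $Z(\bA)/Z(\bQ)\cong\bA/\bQ$, on which $\delta_a$ acts by multiplication by $a^s$. Characters are taken with values in $\bT$.

\begin{lemma}\label{NoSection}
Let $\psi$ be a non-trivial character of $\bA/\bQ$. There is no measurable function $f:\Omega\to\bT$ such that, for every $j$ and every $z\in\bA/\bQ$,
$$f(\delta_{a_j}x)=a_j^sf(x),\qquad f(zx)=f(x)+\psi(z)\qquad\text{for }\rmm_\Omega\text{-a.e. }x.$$
\end{lemma}
\begin{proof}
Suppose $f$ exists. Fix a prime $p$ dividing $a_1$. For $u\in G(\bQ_p)$ put $f_u(x)=f(ux)-f(x)$. Then
\begin{equation}\label{DiffEq}
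f_{\delta_au}\circ\delta_a=a^sf_u\qquad\text{for }a\in\Sigma.
\end{equation}
Let $U\subset G(\bQ_p)$ be the exponential of a product of small balls around $0$ in the spaces $\gog_k(\bQ_p)$, equipped with normalized Haar measure. For $j\geq2$, $a_j$ is a $p$-adic unit, so $\delta_{a_j}$ preserves this probability space. By \eqref{DiffEq}, the law $\nu_U$ of $f_u(x)$ on $U\times\Omega$ is invariant under all $a_j^s$ with $j\geq2$.

Translation is continuous in measure, so $\nu_U$ tends to the point mass at $0$ as $U$ shrinks. By Lemma \ref{NonConc}, applied to the sequence $(a_j^s)_{j\geq2}$, we have $\nu_U\{0\}>0$ for small $U$. The set $\{(u,x):f_u(x)=0\}$ is mapped into itself by $\delta_{a_2}$, and is therefore invariant modulo null sets. Since $\delta_{a_2}$ is mixing on $\Omega$, this set has the form $U'\times\Omega$ modulo null sets. So the subgroup
$$U_0=\{u\in G(\bQ_p):f_u=0\text{ a.e.}\}$$
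has positive Haar measure, and hence is open.

Now let $u\in G(\bQ_p)$ be arbitrary. For a large power $a$ of $a_1$ we have $\delta_au\in U_0$, so $a^sf_u=0$ by \eqref{DiffEq}. Choose a power $b>1$ of $a_2$ that is congruent to $1$ modulo $a^s$, and so close to $1$ in $\bQ_p$ that $\delta_bu\in U_0u$. Then $f_{\delta_bu}=f_u$, and \eqref{DiffEq} gives $f_u\circ\delta_b=b^sf_u=f_u$. By mixing, $f_u$ is constant.

Thus $u\mapsto f_u$ is a homomorphism from $G(\bQ_p)$ to $\bT$. It vanishes on the commutator subgroup, which contains $Z(\bQ_p)$. But on $Z(\bQ_p)\cong\bQ_p$ it equals $\psi$, and $\bQ_p$ is dense in $\bA/\bQ$. This is a contradiction.
\end{proof}

\subsection{The inductive argument}

Let $\Omega_\ab$ be the adelic quotient attached to $G/[G,G]$.

\begin{proposition}\label{Lift}
Assume \eqref{PolyEq}. If an ergodic $\Sigma$-invariant probability measure $\tilde\mu$ on $\Omega$ projects to the uniform measure on $\Omega_\ab$, then $\tilde\mu=\rmm_\Omega$.
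\end{proposition}
\begin{proof}
We use induction on $\dim[G,G]$, the abelian case being trivial. Take $Z$ as above. By the inductive hypothesis, $\tilde\mu$ projects to the uniform measure on $\dot\Omega$. Let $\tilde\mu_y$, $y\in\dot\Omega$, be its conditional measures on the fibers. They are equivariant, as the dilations are invertible.

Let $\nu$ be the law in $\bA/\bQ$ of the difference of two points chosen independently from the same $\tilde\mu_y$, with $y$ uniformly distributed. It is invariant under all $a_j^s$. Its Fourier coefficient at a character $\psi$ is the average over $y$ of the squared modulus of the Fourier coefficient of $\tilde\mu_y$ at $\psi$.

Suppose $\psi_*\nu$ is non-atomic for every non-trivial $\psi$. Then all these coefficients vanish, by Theorem \ref{MainThm} for the sequence $(a_j^s)$. So almost every $\tilde\mu_y$ is uniform, and we are done.

Otherwise some $\psi_*\nu$ has an atom. Then the images of the $\tilde\mu_y$ modulo $\ker\psi$ have atoms for a set of $y$ of positive measure, so $\nu(\ker\psi)>0$. For $a\in\Sigma$, the subgroup $a^s\ker\psi$ is contained in $\ker\psi$ and has the same $\nu$-measure. Hence
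$$C=\bigcap_{a\in\Sigma}a^s\ker\psi$$
is a closed subgroup with $\nu(C)>0$, and $a^sC=C$ for all $a\in\Sigma$.

Write $y(x)\in\dot\Omega$ for the projection of $x$. The function $x\mapsto\tilde\mu_{y(x)}(Cx)$ is invariant and has integral $\nu(C)$, so it is $\tilde\mu$-almost everywhere a positive constant. Therefore there is $k\in\bN$ such that almost every $\tilde\mu_y$ is carried by exactly $k$ orbits $Cx_1,\dots,Cx_k$, each of mass $1/k$. For any $x$ in the fiber over such a $y$, write $x=z_ix_i$ with $z_i\in\bA/\bQ$, and set
$$f(x)=\sum_{i=1}^k\psi(z_i).$$
As $C\subset\ker\psi$, this does not depend on the representatives $x_i$. The function $f$ is measurable, is defined $\rmm_\Omega$-almost everywhere, and satisfies the identities of Lemma \ref{NoSection} for the character $k\psi$. This character is non-trivial because $\bA/\bQ$ is connected, so we have a contradiction.
\end{proof}

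\begin{proof}[Proof of Theorem \ref{NilThm}]
Suppose that no non-trivial character of $X_\ab$ sends $\mu$ to a finitely supported measure. These images are ergodic invariant measures on $\bT$, so they are all non-atomic.

By the Markov--Kakutani theorem, $\mu$ has an invariant lift to $\Omega$. Passing to an ergodic component, we get an ergodic invariant lift $\tilde\mu$. Every non-trivial character $\chi$ of $\Omega_\ab$ has a non-zero multiple that factors through $X_\ab$. Hence $\chi_*\tilde\mu$ is a non-atomic invariant measure, and equals $\rmm_\bT$ by Theorem \ref{MainThm}. So $\tilde\mu$ projects to the uniform measure on $\Omega_\ab$. By Proposition \ref{Lift}, $\tilde\mu=\rmm_\Omega$, and therefore $\mu=\rmm_X$.
\end{proof}

\end{document}
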